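\documentclass{report}
\usepackage{times,amsmath,amssymb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{\bf Approach to the Anyon Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The zero-density quantum phase transition of the nonrelativistic Chern-Simons-Ginzburg-Landau theory is studied in the thermodynamic limit, without perturbation theory. The anyons may have any radial flux profile and repulsive potential of range $R$. For every rational statistics parameter $0<\alpha<1$, the ground-state pressure at chemical potential $\mu$ is proved to depend on these details only through the invariant $y$ of the one-loop renormalization-group flow, up to a relative error of order $\mu R^2|\ln\mu R^2|$. The two-term expansion $P=P_0\mu^2-c\,y\,\mu^{2+\alpha}+o(\mu^{2+\alpha})$ is derived, where $P_0\mu^2$ is the pressure of ideal anyons and $c$ depends only on $\alpha$ and the sign of $y$. At large Chern-Simons level $c$ is shown to be positive, so that the correction-to-scaling exponent is exactly $2\alpha$ there.
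\end{abstract}

\tableofcontents

\chapter*{Preface}

The fixed point of the title is the infrared-stable one of the nonrelativistic Chern-Simons-Ginzburg-Landau (CSGL) theory. In the last chapter of \emph{Boulevard of Broken Symmetries}, Schakel \cite{Schakel} studied the transition this theory undergoes when the chemical potential passes through zero. He reported that the one-loop beta function of Bergman and Lozano \cite{BL} receives no corrections through four loops, and conjectured that it is exact. He concluded that the transition is continuous, with exponents $\nu=\frac12$ and $z=2$.

For two particles, the exactness has long been understood \cite{KL}. Komargodski \emph{et al.} \cite{Kom} give a recent account and note that finite-size corrections with exponent $2\alpha$ are to be expected. They also stress that at the other, attractive fixed point the two-body flow fails to describe many particles. That it does describe a repulsive gas at finite density therefore needs proof.

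The closest rigorous results we know are the following. Lundholm and Seiringer \cite{LS} determined the energy of ideal anyons up to constant factors, and Larson and Lundholm \cite{LL} gave lower bounds for smeared fluxes. Ataei, Lundholm, and Girardot \cite{ALG} found the running coupling in the energy of trial states, in the limit $\alpha\sim1/N$. At fixed $\alpha$, Ataei, Fournais, and Solovej \cite{AFS} established the thermodynamic limit for hard disks and proved that their energy tends to that of ideal anyons as the disks shrink. The leading effect of the interaction on the energy is known for bosons \cite{LY} and for fermions \cite{LaS}, where one expands about a free gas.

In this report we obtain that leading effect for fractional statistics, where the ideal gas is itself unsolved. We also show that the one-loop flow governs the equation of state up to an error of the order expected from effective-range corrections, apart from a logarithm.

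The results are stated in Chap.~\ref{chap:res}. In Chap.~\ref{chap:frozen} we prove that static fluxes lower the ground-state energy by at most a constant each, whatever the size of the system. This yields density bounds uniform in the volume. In Chap.~\ref{chap:rg} we use them to find the form of the ground state at short distances, and then to compare different regularizations.

\chapter*{Notation}

We set $\hbar=2m=1$. The particles move in a square $\Omega$ of side $L$, with Dirichlet boundary conditions. Wave functions are symmetric and are extended by zero outside $\Omega$. The disk of radius $s$ about the origin is $B_s$. The statistics parameter is $\alpha=p/q$ in lowest terms, with $0<\alpha<1$ except in Sec.~\ref{sec:hall}.

The letter $C$ denotes positive constants which may change from line to line. They depend at most on $\alpha$, unless stated otherwise, and so do the constants implied by $O(\cdot)$. In particular, they do not depend on $L$, $R$, or the form of the interaction. In the proofs, $R$ is taken sufficiently small and $L$ sufficiently large.

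\chapter{Zero-Density Transition\label{chap:res}}

In this chapter we define the regularized theory (Sec.~\ref{sec:model}) and state what will be proved about it (Sec.~\ref{sec:eos}).

\section{CSGL Theory}\label{sec:model}

When the statistical gauge field is eliminated and a short-distance cutoff is introduced, the $N$-particle sector of the theory has the Hamiltonian
\begin{equation}\label{H}
H=\sum_j\D_j^2+2\sum_{i<j}v(|\x_i-\x_j|),\qquad
\D_j=-i\nabla_j+\sum_{k\ne j}\av(\x_j-\x_k),
\end{equation}
with $\av(\x)=f(|\x|)\nabla\arg\x$. As in the renormalization-group calculation of Ref.~\cite{Schakel}, there is no background field.

We call $(f,v)$ a \emph{model of range $R$} if $f=\alpha$ and $v=0$ for $r\ge R$, the real function $f(r)/r$ is bounded, and $v\ge0$ is bounded apart from a possible hard core. A model of range $R$ is also one of any larger range.

With $E_N$ the ground-state energy, the pressure is
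\begin{equation}
P(\mu)=-\lim_{L\to\infty}\frac{\cE}{L^2},\qquad \cE=\inf_N\,(E_N-\mu N).
\end{equation}
Squares separated by corridors of width $R$ do not interact, because their mutual statistical potential is a pure gauge \cite[Lemma 3.1]{LS}. By subadditivity, the limit exists and
\begin{equation}\label{sup}
P=\sup_L\frac{-\cE}{(L+R)^2}.
\end{equation}
For $\mu\le0$ the pressure vanishes.

Ideal anyons have $f\equiv\alpha$ and $v=0$, the energy being minimized over smooth functions that vanish near coinciding points. Lundholm and Seiringer \cite{LS} proved that for them
\begin{equation}\label{LSbound}
C_1\alpha N^2\,[1-O(1/N)]\le L^2E_N\le C_2\alpha N^2+O(N),
\end{equation}
with absolute constants $C_1,C_2>0$. By scaling, their pressure is $P_0\mu^2$, where $1/(4C_2\alpha)\le P_0<\infty$.

The relative motion of two particles is governed by $2h$, where
\begin{equation}
h=(-i\nabla+\av)^2+v
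\end{equation}
acts on even functions. Let $u$ be the regular radial solution of $hu=0$. It is nonnegative and nondecreasing, and can be normalized such that
\begin{equation}\label{u}
u(r)=r^\alpha-y\,r^{-\alpha}\qquad(r\ge R).
\end{equation}
The running coupling $g=ru'/u$ obeys $rg'=f^2+r^2v-g^2$. Outside the range of the interaction, therefore,
\begin{equation}\label{flow}
-r\frac{\dd g}{\dd r}=g^2-\alpha^2,\qquad y=r^{2\alpha}\,\frac{g-\alpha}{g+\alpha}.
\end{equation}
In the variables $\lambda=\pi g$ and $1/\theta=2\pi\alpha$ of Ref.~\cite{Schakel}, this is the one-loop flow $\beta(\lambda)\propto4\lambda^2-\theta^{-2}$, and $y$ is its invariant. Since $g\ge0$, we have $|y|\le R^{2\alpha}$.

For example, hard disks of diameter $a$ have $y=a^{2\alpha}$. A uniformly smeared flux with $v=0$ has $y<0$. Adding the Pauli term $v=f'/r$ to it gives $y=0$.

\section{Equation of State}\label{sec:eos}

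We shall prove the following statements for every rational $0<\alpha<1$.
\begin{itemize}
\item[(i)] \emph{The one-loop flow is exact at finite density.} There is a function $\cP$, depending only on $\alpha$, such that every model of range $R$ satisfies
\begin{equation}\label{main1}
\left|\frac{P(\mu)}{\mu^2}-\cP(y\mu^\alpha)\right|\le C\mu R^2\,|\ln\mu R^2|
\end{equation}
for $0<\mu R^2\le1/C$.

\item[(ii)] \emph{The leading correction to scaling is universal.} There are constants $0\le c_+\le c_-<\infty$, depending only on $\alpha$, such that $\cP(y)=P_0-c_\pm y+o(y)$ as $y\to0^\pm$. For a given model this means that
\begin{equation}\label{main2}
P(\mu)=P_0\,\mu^2-c_\pm\,y\,\mu^{2+\alpha}+o(\mu^{2+\alpha})\qquad(\mu\to0^+),
\end{equation}
where $\pm$ is the sign of $y$.

\item[(iii)] \emph{The correction is present at large level.} If $\alpha\ln q$ is smaller than a certain absolute constant, then $c_+>0$. This includes $\alpha=1/q$ for all large $q$.
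\end{itemize}

Because $P$ is convex, (\ref{main2}) implies that the density vanishes continuously, $n\sim2P_0\mu$. This is the thermodynamic content of $\nu=\frac12$, $z=2$. A Legendre transformation gives the energy density
\begin{equation}
e(n)=\frac{n^2}{4P_0}+c_\pm\,y\left(\frac{n}{2P_0}\right)^{2+\alpha}+o(n^{2+\alpha}).
\end{equation}
In case (iii), the relative correction for $y\ne0$ is exactly of order $\xi^{-2\alpha}$, where $\xi=\mu^{-1/2}$. The pressure then also determines $y$, so that the trajectories of (\ref{flow}) are the only ones along which it is preserved to the accuracy (\ref{main1}).

From now on we set $\mu=1$ by rescaling lengths. The critical region then corresponds to small $R$.

\chapter{Frozen Fluxes\label{chap:frozen}}

To study a few particles in the ground state, one holds them fixed and bounds the energy of the others from below. For bosons or fermions, the others simply form a system with fewer particles. A frozen anyon, however, leaves its flux behind, and this is felt at any distance. In this chapter we show that such a flux lowers the energy by a bounded amount only. The potential $v$ is assumed bounded until Sec.~\ref{sec:flow}; no estimate depends on its size.

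\section{Local Exclusion}\label{sec:excl}

We need a version of the local exclusion principle of Lundholm and Solovej \cite{LSol} which survives when an arbitrary bounded vector potential $\A(\x_j)$ is added to each $\D_j$. Let $Q$ be a square of side $b\ge5R$. We claim that for two particles
\begin{equation}\label{pair}
\int_{Q^2}|\psi|^2\le Cb^2\int_{Q^2}\left(|\D_1\psi|^2+|\D_2\psi|^2\right),
\end{equation}
where $C$ is an absolute constant divided by $\sin^2(\pi\alpha/2)$.

To prove this, we exchange the particles along a three-legged junction, a device used by Levin and Wen \cite{LW} to detect statistics. Draw an equilateral triangle of circumradius $b/4$ about the center of $Q$. Choose points $P_1,P_2,P_3$ and $O$ in disks of radius $b/100$ about its vertices and its center. Starting from $(P_1,P_2)$, move the first particle to $P_3$, then the second to $P_1$, and then the first to $P_2$, each time along straight legs through $O$.

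Every leg is traversed once in each direction, so the line integral of $\A$ cancels. The particles stay more than $R$ apart, and their relative coordinate turns through $\pm\pi$. For smooth symmetric $\psi$ it follows that
\begin{equation}
|1-e^{i\pi\alpha}|\,|\psi(P_1,P_2)|\le\int_{\rm path}|\D\psi| .
\end{equation}
We square this and average over the four points. At each stage of the path, the moving particle has a probability density at most $C/b^2$ and is independent of the one at rest. This gives (\ref{pair}) with the left-hand side restricted to the product of two of the small disks. The Poincar\'e inequality for $|\psi|$ on $Q^2$, together with the diamagnetic inequality $|\nabla|\psi||\le|\D\psi|$, removes the restriction.

For a many-particle function $\Psi$ and a weight $w$ we write
\begin{equation}
T[w]=\sum_j\int w(\x_j)|\D_j\Psi|^2,\qquad n[w]=\sum_j\int w(\x_j)|\Psi|^2 .
\end{equation}
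A set in place of $w$ stands for its indicator function.

Suppose that $m\ge2$ particles are in $Q$. We apply (\ref{pair}) to each of their pairs, including the fluxes of all other particles in $\A$, and sum. This gives an energy of at least $m/(Cb^2)$, so that in general $T[Q]\ge(n[Q]-\|\Psi\|^2)/(Cb^2)$. Tiling the plane, we obtain for $5R\le b\le1$ and $|\nabla\ln w|\le2$
\begin{equation}\label{excl}
T[w]\ge\frac{n[w]}{Cb^2}-\frac{C}{b^4}\,\|\Psi\|^2\int w .
\end{equation}
Tiling only $\Omega$, with $b$ a small constant, gives $H-N\ge N-CL^2$ for every $\A$.

\section{Density Bounds}\label{sec:dens}

We say that a bounded static potential $\A$ on $\Omega$ has \emph{$k$ defects} if
\begin{equation}\label{defects}
\A(\x)=\sum_{i=1}^k\frac{j_i}{q}\,\nabla\arg(\x-\z_i),\qquad j_i\in\mathbb Z,
\end{equation}
outside the unit disks about $\z_1,\dots,\z_k$. Inside these disks it is arbitrary. A frozen particle is an example of a defect.

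We charge an energy $\Lambda\ge2$ for each defect and define
\begin{equation}
\cG=\inf_{N,k,\A}\bigl(E_N[\A]-N+\Lambda k\bigr),
\end{equation}
which is finite by the preceding section. A choice $(N,k,\A)$ is called \emph{nearly optimal} if $E=E_N[\A]-N$ satisfies $E+\Lambda k<\cG+1$. Let $\Psi$ be a normalized ground state of such a choice. In this section the constants may also depend on $\Lambda$, and $R$ is small depending on $\Lambda$.

When $l\le6$ particles are held fixed, the others see $l$ additional defects. The energy of the others, with $N$ subtracted, is therefore at least $E-\Lambda_1$, where $\Lambda_1=6\Lambda+7$. We use this in two ways.

First, let $\omega$ be a real Lipschitz function, symmetric in all particles except the $j$th. Testing the Schr\"odinger equation with $\omega^2\Psi$ gives
\begin{equation}\label{ims}
\langle\omega\Psi,(H-N-E)\,\omega\Psi\rangle=\|\Psi\nabla\omega\|^2,
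\end{equation}
and thus $\|\D_j(\omega\Psi)\|^2\le\|\Psi\nabla\omega\|^2+\Lambda_1\|\omega\Psi\|^2$. For an arbitrary point $\x_0$ we take
\begin{equation}
\omega=\zeta(\x_j)\,\cN^3,\qquad\zeta(\x)=e^{-|\x-\x_0|},\qquad\cN=1+\sum_i\zeta^2(\x_i).
\end{equation}
Since $|\nabla\cN|^2\le4\cN$, we have $|\nabla\omega|\le7\omega$. Summing over $j$, we find $T[\zeta^2]\le Cn[\zeta^2]$ in the state $\cN^3\Psi$. Comparison with (\ref{excl}) for small enough $b$ yields $\langle\cN^7\rangle\le C\langle\cN^6\rangle$, and hence $\langle\cN^7\rangle\le C$.

Second, let $\rho_l$ be the $l$-particle density, normalized to $N!/(N-l)!$. Let $\tau_l$ be defined in the same way, with $|\Psi|^2$ replaced by $\sum_{j\le l}|\D_j\Psi|^2$. We test the Schr\"odinger equation with $\Psi$ times a nonnegative function of $\x_1,\dots,\x_l$. The result is an inequality of the type introduced by M. and T. Hoffmann-Ostenhof \cite{HO},
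\begin{equation}\label{sub}
\tfrac12\nabla^2\rho_l\ge\tau_l+(2v_{12}-\Lambda_1)\rho_l ,
\end{equation}
valid in the sense of distributions on $\mathbb R^{2l}$. Here $v_{12}=v(|\x_1-\x_2|)$, a term which is absent for $l=1$.

By the mean-value inequality for subsolutions, $\rho_l$ is bounded by $C$ times its integral over a unit ball. The moments of $\cN$ control this integral. Testing (\ref{sub}) with a bump function then bounds $\tau_l$. Altogether, for $l\le6$ and any ball of radius $d\le1$ in $\mathbb R^{2l}$,
\begin{equation}\label{bounds}
\rho_l\le C,\qquad\int_{\rm ball}(\tau_l+v_{12}\rho_l)\le Cd^{2l-2}.
\end{equation}

The energy per unit area in clusters of diameter at most $d$ consequently satisfies
\begin{equation}\label{sl}
s_l(d):=\frac1{L^2}\int_{{\rm diam}\le d}\left(\tau_l+v_{12}\rho_l+\frac{\rho_l}{d^2}\right)\le Cd^{2l-4}
\end{equation}
for $d$ up to any fixed constant. We shall also need that
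\begin{equation}\label{dyadic}
\sum_d d^{-2}s_l(d)\le C\qquad(3\le l\le6),
\end{equation}
where $d$ runs through $R,2R,4R,\dots$ up to a fixed constant.

For $l\ge4$ this follows from (\ref{sl}). For $l=3$, let $Y\in\mathbb R^4$ be orthonormal relative coordinates. We test (\ref{sub}) with $(|Y|^2+\epsilon)^{-1}$, smoothly cut off at large $|Y|$. This function is superharmonic away from the cutoff, and $\rho_3$ is bounded. Letting $\epsilon\to0$, we find
\begin{equation}
\frac1{L^2}\int_{|Y|\le C}\frac{\tau_3+v_{12}\rho_3}{|Y|^2}\le C .
\end{equation}
This takes care of the first two terms of $s_3$. The third is bounded by the first at a larger diameter, by (\ref{pair}) applied to a square of side $5d$ centered at $\x_3$.

\section{Removing the Defects}\label{sec:surgery}

We now show that a nearly optimal choice has no defects, provided $\Lambda$ is large and $R$ is small. The idea is to cut out a disk around a defect and to refill it with fewer than $q$ particles carrying the same flux modulo an integer. This is the only step that requires $\alpha$ to be rational. In this section $C$ is independent of $\Lambda$, while $C_\Lambda$ may depend on it.

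Suppose that $k\ge1$. A defect whose disk misses $\Omega$ can be gauged away, which would save $\Lambda$. We may therefore choose the origin in $\Omega$, within unit distance of some $\z_i$.

Moreover, at most $Cs^2$ defects are centered in $B_s$ when $s\ge1$. Indeed, a gauge transformation moves their total flux to the origin, as seen from outside $B_{s+2}$. They can then be replaced by $Cs^2$ defects covering that disk.

\paragraph{Separating close pairs.}
Fix $S>20$ and let
\begin{equation}
\delta=\min_{i\ne j}\bigl[\,|\x_i-\x_j|+(|\x_i|-S-1)_+\bigr].
\end{equation}
Let $\chi$ equal $0$ for $\delta\le2R$, equal $1$ for $\delta\ge2\sqrt R$, and be linear in $\ln\delta$ in between. On its support, every particle in $B_{S+1}$ is at least $2R$ away from all others. Because $\rho_2$ is bounded,
\begin{equation}\label{chi}
1-\|\chi\Psi\|^2+\|\Psi\nabla\chi\|^2\le\frac{C_\Lambda S^2}{|\ln R|}.
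\end{equation}

\paragraph{Cutting.}
Take $20\le s\le S$. We split $\chi\Psi$ according to which particles lie in $B_s$, and fix the positions of these inner particles. What remains is a function $\psi$ of the outer particles.

To make it vanish on an inner boundary, we use a radial version of the norm-preserving deformation and gauge correction of Ataei, Fournais, and Solovej \cite[Prop.~3.1]{AFS}. Define $\F(\x)=F(|\x|)\,\x/|\x|$ by
\begin{equation}
F(r)=s+\left(\frac{r-s+2}{3}\right)^3\qquad(s-2\le r\le s+1),
\end{equation}
with $F(r)=r$ beyond $s+1$ and $F(r)=rs/(s-2)$ below $s-2$. This map is the gradient of a strictly convex function. It has Lipschitz constant at most $2$ and moves points outward by at most $2$.

With $J=FF'/r$ its Jacobian, we put for $|\x_j|>s-2$
\begin{equation}
\tilde\psi(\x_1,\x_2,\dots)=\psi\bigl(\F(\x_1),\F(\x_2),\dots\bigr)\prod_jJ^{1/2}(\x_j).
\end{equation}
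This function has the same norm as $\psi$. It vanishes on the circle of radius $s-2$, where $J^{1/2}$ goes to zero linearly. It also vanishes outside $\Omega$, because $\Omega$ is convex and contains the origin.

Let us pull the vector potentials back along with $\psi$. The kinetic energy then changes only in the ring $s<|\x|<s+1$ of the original coordinates. It increases by at most $8T[{\rm ring}]+n[W]$, where $W=2|\nabla\ln J^{1/2}|^2$ is supported in the ring and obeys, in those coordinates,
\begin{equation}
W\le C(|\x|-s)^{-2/3}.
\end{equation}
No potential energy is created, since all distances affected by the deformation remain at least $R$.

\paragraph{Restoring the gauge.}
For the same reason, every particle flux affected by the deformation is seen as a point flux. The pulled-back potentials are brought to standard form by three kinds of gauge functions.
\begin{itemize}
\item[(a)] For two outer particles we use $\arg[\F(\x_i)-\F(\x_j)]-\arg(\x_i-\x_j)$. It is single valued and symmetric, because the two vectors have a positive scalar product.

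\item[(b)] For an inner particle at $\x'$ we use $\arg[\F(\x)-\x']-\arg\x$, which is single valued since $|\F(\x)|>|\x'|$. We do the same for the $k_{\rm in}$ defects with $|\z_i|<s-4$. All these fluxes are thereby collected at the origin, where they add up to a multiple of $1/q$.

\item[(c)] For the remaining defects we use the angle subtended at $\z_i$ by the segment from $\x$ to $\F(\x)$. This can be singular only for the $k_{\rm near}$ defects with $\bigl||\z_i|-s\bigr|\le4$. For these we multiply it by a cutoff which vanishes within distance $5$ of $\z_i$ and equals $1$ beyond distance $6$. The static potential stays bounded and has the form (\ref{defects}) outside the disks of radius $6$. Each of them is covered by an absolute number $C_0$ of defects.
\end{itemize}

\paragraph{Refilling.}
Since $p$ and $q$ are coprime, the flux collected at the origin equals $m\alpha$ modulo an integer for some $0\le m<q$. The integer part is a pure gauge.

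We insert $m$ particles in fixed, separated wave packets in $\Omega\cap B_2$, at an energy cost $C$. The gauge functions $\arg(\x-\x')-\arg\x$ show that the outer particles see them as the required flux at the origin. The new particles in turn see everything else as a pure gauge. After symmetrization, which is harmless as the supports are disjoint, we have a trial state with at most $k-k_{\rm in}+C_0k_{\rm near}$ defects.

We apply the definition of $\cG$ to this state, integrate over the positions of the discarded particles, and sum over their number. With (\ref{ims}) and $E+\Lambda k<\cG+1$, this yields
\begin{equation}\label{Z}
Z(s)\le C+\|\Psi\nabla\chi\|^2\qquad(20\le s\le S),
\end{equation}
where
\begin{equation}
Z(s)=\Lambda(k_{\rm in}-C_0k_{\rm near})\|\chi\Psi\|^2+T[B_s]-n[B_s]-8T[{\rm ring}]-n[W]
\end{equation}
is evaluated in the state $\chi\Psi$.

\paragraph{Averaging.}
We average $Z$ over all $s\ge20$ with probability density $\eta e^{-\eta(s-20)}$. Let $w(\x)$ be the probability that $s>|\x|$. The probability that $\x$ lies in the ring is at most $(e^\eta-1)w$, and the average of $W$ is at most $C\eta w$. The probability that a defect counts in $k_{\rm near}$ is at most $e^{8\eta}-1$ times the probability that it counts in $k_{\rm in}$.

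We take $\eta$ to be a small absolute constant. Since $k_{\rm in}\ge1$, the average satisfies
\begin{equation}
\overline Z\ge\tfrac12\Lambda\|\chi\Psi\|^2+\tfrac12T[w]-2n[w]\ge\left(\tfrac12\Lambda-C\right)\|\chi\Psi\|^2,
\end{equation}
where (\ref{excl}) was used in the last step.

On the other hand, once the right-hand side of (\ref{chi}) is below $\frac12$, the bound on the number of defects and (\ref{bounds}) give $Z(s)\le C_\Lambda s^2$ for all $s$. Together with (\ref{Z}), this implies
\begin{equation}
\overline Z\le C+C_\Lambda S^2e^{-\eta S}.
\end{equation}
Choosing first $\Lambda$ large, then $S$ large, and then $R$ small, we arrive at a contradiction. Hence $k=0$.

We fix this value of $\Lambda$. The true ground state is then nearly optimal, and all estimates of Sec.~\ref{sec:dens} apply to it. In particular, $k$ defects lower $\cE$ by at most $\Lambda k+1$.

For later reference we record the dependence on $q$. The constant in (\ref{pair}) and the cost of the wave packets are bounded by a fixed power of $q$. The same is therefore true of $\Lambda$. It is also true of the constants in Sec.~\ref{sec:dens}, which are polynomial in $q$ and $\Lambda$.

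\chapter{Renormalization Group\label{chap:rg}}

In this chapter we determine the form of the ground state when two particles are close (Sec.~\ref{sec:pairs}), and the response of the energy to a change of the interaction (Sec.~\ref{sec:adia}). Statements (i)--(iii) are then derived in Secs.~\ref{sec:flow}--\ref{sec:pos}. The odd values of $\alpha$ are treated in Sec.~\ref{sec:hall}.

\section{Close Pairs}\label{sec:pairs}

Let $\Psi$ be a ground state, and write $\rr=\x_1-\x_2$, $\X=\frac12(\x_1+\x_2)$, and $\hat r=(r^2+R^2)^{1/2}$. We isolate the pair by the cutoff
\begin{equation}
\chi=\vartheta(r)\,\vartheta_\Omega(\X)\prod_{j\ge3}\left[1-\vartheta\!\left(\frac{|\x_j-\X|}{4\hat r}\right)\right].
\end{equation}
Here $\vartheta$ falls smoothly from $1$ to $0$ on $[\frac12,1]$, while $\vartheta_\Omega$ vanishes within distance $1$ of the walls and equals $1$ beyond distance $2$.

On the support of $\chi$, the function
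\begin{equation}
\Theta=\alpha\sum_{j\ge3}\bigl[\arg(\x_j-\x_1)+\arg(\x_j-\x_2)-2\arg(\x_j-\X)\bigr]
\end{equation}
is single valued and even in $\rr$. After this gauge transformation, the other particles see the pair as a point flux $2\alpha$ at $\X$. The variables then separate, and $\phi=e^{i\Theta}\chi\Psi$ satisfies
\begin{equation}\label{sep}
(2h+K)\phi=G,\qquad G=e^{i\Theta}[H,\chi]\Psi+\Lambda_1\phi .
\end{equation}
The operator $K$ is the Hamiltonian of $\X,\x_3,\dots,\x_N$ plus the constant $\Lambda_1-N-\cE$, with Dirichlet conditions at $|\x_j-\X|=R$. It commutes with $h$. For fixed $\X$ the pair is a single defect, so that $K\ge0$ by Sec.~\ref{sec:surgery}.

In this section and the next, inner products that involve $\X,\x_3,\dots,\x_N$ include the factor $N(N-1)/(2L^2)$.

Let $m$ be the number of other particles within $4\hat r$ of $\X$. Then
\begin{equation}
\bigl|[H,\chi]\Psi\bigr|^2\le C\Bigl(|\Psi|^2+|\D_1\Psi|^2+|\D_2\Psi|^2+\frac{m^4}{\hat r^4}|\Psi|^2+\frac{m^2}{\hat r^2}{\sum_j}'|\D_j\Psi|^2\Bigr),
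\end{equation}
where the primed sum runs over the pair and these $m$ particles. The first three terms are controlled by $s_2(1)$. The last two are sums over clusters of three to six particles, with diameter at most $8\hat r$, and are controlled by (\ref{dyadic}). Thus $\|G\|\le C$. Since $h$ and $K$ are nonnegative and commute, it follows that
\begin{equation}\label{H2}
\|h\phi\|+\|h^{1/2}K^{1/2}\phi\|\le C .
\end{equation}

What remains is a problem in the single variable $\rr$. We write $h[\psi,\psi']$ for the form of $h$ and $h[\psi]=h[\psi,\psi]$. We denote the angular average of $\psi$ by $\psi_0$, and put $\psi_\perp=\psi-\psi_0$.

For $r>R$, the partial wave with even angular momentum $\ell$ feels the potential $(\ell+\alpha)^2/r^2\ge\alpha^2/r^2$. Together with the radial kinetic energy, this gives for $b\ge2R$
\begin{equation}\label{hardy}
\|\omega\psi\|^2+\|\psi_0(b)\|^2\le Ch[\psi],\qquad\omega=\frac1{\max(r,b)} .
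\end{equation}
For $\ell\ne0$, the potential is at least $(2-\alpha)^2/r^2$. Therefore
\begin{equation}\label{agmon}
{\rm Re}\,\langle\omega^2\phi_\perp,h\phi\rangle=h[\omega\phi_\perp]-\|\phi_\perp\nabla\omega\|^2\ge\left[1-\frac1{(2-\alpha)^2}\right]h[\omega\phi_\perp].
\end{equation}
By (\ref{H2}) and (\ref{hardy}), the left-hand side is at most $Ch[\omega\phi_\perp]^{1/2}$. We conclude that
\begin{equation}\label{perp}
h[\omega\phi_\perp]+\|\omega^2\phi_\perp\|^2\le C.
\end{equation}

For the $s$ wave, Green's identity gives
\begin{equation}\label{green}
\frac{\phi_0(b)}{u(b)}=\frac1{2\alpha}\int_0^1\dd r\,r\,k_b(r)\,(h\phi)_0(r),
\end{equation}
where $k_b=r^{-\alpha}$ for $r>b$ and $k_b=b^{-\alpha}u(r)/u(b)$ for $r<b$. We define
\begin{equation}
\gamma=\frac{\phi_0(2R)}{u(2R)},\qquad\Phi=\phi-\gamma u,\qquad\cC=\|\gamma\|^2 .
\end{equation}
The number $\cC$ is the anyonic counterpart of Tan's contact \cite{Tan}, per unit area. Since $0\le k_b\le r^{-\alpha}$ and $\alpha<1$, the Cauchy-Schwarz inequality in (\ref{green}) yields
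\begin{equation}\label{contact}
\cC\le C,\qquad\left\|\frac{\phi_0(b)}{u(b)}-\gamma\right\|\le Cb^{1-\alpha}.
\end{equation}

Near the origin we use the norm
\begin{equation}
\|\psi\|_R^2=\int_{r<2R}\Bigl[\,\|(-i\nabla+\av)\psi\|^2+(v+R^{-2})\|\psi\|^2\Bigr].
\end{equation}
The function $\Phi_0$ vanishes at $r=2R$ and solves $h\Phi_0=(h\phi)_0$. Multiplying by $\Phi_0$ and using the Poincar\'e inequality on the disk, we find $\|\Phi_0\|_R\le CR$. The other waves are covered by (\ref{perp}) with $b=2R$. For $u$ we integrate by parts and use (\ref{u}). In summary,
\begin{equation}\label{local}
\|\Phi\|_R\le CR,\qquad\|u\|_R\le CR^\alpha,\qquad u(2R)\ge\alpha R^\alpha .
\end{equation}

Finally, let $n_2(b)$ be the expected number of pairs closer than $b$, per unit area. Those removed by $\chi$ have a third particle nearby or lie near a wall. From (\ref{bounds}), (\ref{perp}), and (\ref{contact}) we thus obtain
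\begin{equation}\label{n2}
n_2(b)\le C\left(\cC\,b^{2+2\alpha}+b^4+L^{-1}\right)\qquad(2R\le b\le\tfrac12).
\end{equation}
Since $\alpha$ and $1-\alpha$ are at least $1/q$, the constant here is again bounded by a fixed power of $q$.

\section{Adiabatic Relation}\label{sec:adia}

Consider a differentiable family of models of range $R$, and denote the derivative by a dot. Suppose that
\begin{equation}\label{kappa}
|\dot\av|\le\kappa/R,\qquad|\dot v|\le\kappa\,(v+R^{-2}),
\end{equation}
so that $|\dot h[\psi,\psi']|\le C\kappa\|\psi\|_R\|\psi'\|_R$.

Differentiating $hu=0$ gives
\begin{equation}\label{udot}
\dot h[u,\psi]=-h[\dot u,\psi]
\end{equation}
for compactly supported $\psi$. Taking for $\psi$ the function $u$ cut off far away, and using $\dot u=-\dot y\,r^{-\alpha}$ outside $R$, we find $\dot h[u]=4\pi\alpha\dot y$. In particular, $|\dot y|\le C\kappa R^{2\alpha}$.

At finite $L$, the energy $\cE$ is locally Lipschitz along the family. Wherever it is differentiable, $\dot\cE=\langle\dot H\rangle$ in any ground state. This is a sum over pairs closer than $R$, in which we insert $1=\chi^2+(1-\chi^2)$. The second part involves triples of diameter at most $8R$ and pairs near the walls. By (\ref{bounds}) and (\ref{sl}),
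\begin{equation}\label{HF}
\dot\cE/L^2=2\dot h[\phi]+O\bigl(\kappa(R^2+L^{-1})\bigr).
\end{equation}
Substituting $\phi=\gamma u+\Phi$ and using (\ref{local}), we arrive at
\begin{equation}\label{tan}
\dot\cE/L^2=8\pi\alpha\,\cC\,\dot y+O\bigl(\kappa(R^{1+\alpha}+L^{-1})\bigr).
\end{equation}

The error $R^{1+\alpha}$ comes from the cross term alone, and it can be improved when $\dot y=0$. In that case $\dot u$ is supported in $r\le R$. Equation (\ref{udot}) with $\psi=\dot u$ then gives $\|\dot u\|\le C\kappa R^{1+\alpha}$. By (\ref{udot}) and (\ref{sep}), the cross term is
\begin{equation}\label{cross}
\dot h[\gamma u,\Phi]=-\langle\gamma\dot u,h\phi\rangle=\tfrac12\langle\gamma\dot u,K\phi-G\rangle .
\end{equation}

Equations (\ref{H2}) and (\ref{hardy}) show that $\|K^{1/2}\gamma\|\le CR^{-\alpha}$, and that $K^{1/2}\phi$ has norm at most $CR$ on $r<R$. The term with $K$ is therefore $O(\kappa R^2)$. So is the term with $\Lambda_1\phi$, because $\rho_2$ is bounded.

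For $r<R$, the rest of $G$ is supported where a third particle is within $6R$ of $\X$, or where $\X$ is near a wall. Since $\rho_2$ and $\rho_3$ are bounded, $\gamma$ has norm at most $CR^{-\alpha}(R+L^{-1/2})$ on this set. Collecting the terms, we have
\begin{equation}\label{invariant}
|\dot\cE|/L^2\le C\kappa\,(R^2+L^{-1/2})\qquad\mbox{if }\dot y=0 .
\end{equation}

\section{Exactness of the Flow}\label{sec:flow}

We shall deform an arbitrary model of range $R$ into one which depends only on $R$ and $y$. To this end we add the potential $t/R^2$ on $r<R$, and let $t$ run from $0$ to $\infty$. At finite $L$, the energy converges monotonically to that with a hard core of diameter $R$.

Let us first check that very large $t$ are unimportant. Put $U^2(\rr)=L^{-2}\int\dd^2X\,\rho_2$. Equation (\ref{sub}) and the diamagnetic inequality imply $(-\nabla^2+v)U\le\frac12\Lambda_1U\le C$, where $v$ includes the added potential. For $t\ge1$ we compare $U$ on $r<2R$ with the supersolution
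\begin{equation}
V(r)=\begin{cases}
\dfrac1t+\dfrac{I_0(\sqrt t\,r/R)}{\sqrt t\,I_1(\sqrt t)},&r\le R,\\[3mm]
V(R)+\ln\dfrac rR-\dfrac{r^2-R^2}{8R^2},&R\le r\le2R,
\end{cases}
\end{equation}
where $I_0$ and $I_1$ are modified Bessel functions. The maximum principle gives $U\le CV$. Consequently, at fixed flux profile,
\begin{equation}\label{tail}
0\le\frac1{L^2}\frac{\dd\cE}{\dd t}=\frac1{R^2}\int_{r<R}U^2\le Ct^{-3/2}.
\end{equation}
The interval $t>t_0:=R^{-4}$ thus changes $\cE/L^2$ by only $O(R^2)$.

To keep $y$ fixed while $t$ grows, we replace $f=\alpha$ by a constant $\sigma$ in the shell $R<r<MR$. Solving $rg'=\sigma^2-g^2$ there, we find
\begin{equation}
g(MR)=\sigma\,\frac{g(R)+\sigma\tanh(\sigma\ln M)}{\sigma+g(R)\tanh(\sigma\ln M)} .
\end{equation}
The differential equation shows that this increases with $g(R)$ and has a positive derivative with respect to $\sigma>0$. At $\sigma=0$ it is at most $1/\ln M$, whereas in the original model it is at least $\alpha\tanh(\alpha\ln M)$. We fix $M=M(\alpha)$ so large that the second number exceeds the first.

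There is then a unique $\sigma(t)$ which keeps $g(MR)$, and hence $y$, at its initial value. It decreases from $\alpha$ to a limit $\sigma_\infty>0$ determined by $y/R^{2\alpha}$. By the implicit function theorem, $\sigma$ is a smooth function of ${\rm arccot}\,g(R)$ and $y/R^{2\alpha}$, which vary in a compact set. Since $g(R)\ge\sqrt t\,I_1(\sqrt t)/I_0(\sqrt t)$, it follows that
\begin{equation}
|\sigma(t_0)-\sigma_\infty|\le Ct_0^{-1/2}=CR^2 .
\end{equation}

The deformation proceeds in three steps, all within the models of range $MR$.
\begin{itemize}
\item[(a)] We raise $t$ from $0$ to $t_0$ at constant $y$. Here (\ref{kappa}) holds with $\kappa=C[(1+t)^{-1}+|\dot\sigma|]$, whose integral is $O(|\ln R|)$, and (\ref{invariant}) applies.
\item[(b)] We change $\sigma(t_0)$ to $\sigma_\infty$. By (\ref{tan}), this changes $\cE/L^2$ by $O(R^2)$.
\item[(c)] We let $t\to\infty$, using (\ref{tail}).
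\end{itemize}
The final model has a hard core of diameter $R$ and flux $\sigma_\infty$ in the shell. It depends only on $R$ and $y$.

If the original model has a hard core, we approximate it by increasing bounded potentials at finite $L$. This is allowed because the estimates are uniform in $v$, and the final energy is continuous in $y$. Letting $L\to\infty$, we conclude that any two models of range $R$ with the same $y$ satisfy
\begin{equation}\label{same}
|P-P'|\le CR^2|\ln R| .
\end{equation}

Without the compensating shell, the same deformation ends at hard disks of diameter $R$, while $y$ increases by at most $2R^{2\alpha}$. Equations (\ref{tan}) and (\ref{tail}) then give
\begin{equation}\label{hard}
|P-P_{\rm hard}(R)|\le CR^{2\alpha}.
\end{equation}
Now $P_{\rm hard}(R)\le P_0$ by the variational principle. Conversely, every trial state of the ideal gas is admissible for sufficiently small disks. Hence $P_{\rm hard}(R)\to P_0$ by (\ref{sup}), in agreement with Ref.~\cite{AFS}. All models therefore have $P\to P_0$ as $R\to0$.

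A convenient family is given by
\begin{equation}\label{family}
f=0,\qquad v=t/R^2\qquad(r<R).
\end{equation}
We denote its pressure by $P(R,t)$. Its invariant is $y=R^{2\alpha}\hat y(t)$, where $\hat y$ is smooth, has a positive derivative, and increases from $-1$ towards $1$. Let $t_*>0$ be the zero of $\hat y$.

For $y>0$ we define $\cP(y)$ as the pressure of hard disks of diameter $y^{1/(2\alpha)}$. For $y<0$ we set $\cP(y)=P(|y|^{1/(2\alpha)},0)$, and we put $\cP(0)=P_0$. Since $|y|^{1/(2\alpha)}\le R$, statement (i) for $y\ne0$ is a case of (\ref{same}). For $y=0$, we compare with $P(R',t_*)$ and let $R'\to0$. This completes the proof of (i).

\section{Correction to Scaling}\label{sec:corr}

We next study the slope
\begin{equation}
\Sigma(y)=\frac{P_0-\cP(y)}{y}.
\end{equation}
It is bounded near $y=0$. To see this, put $a=|y|^{1/(2\alpha)}$. By (\ref{hard}), both $\cP(y)$ and $P(a,t_*)$ lie within $C|y|$ of $P_{\rm hard}(a)$, while $P(a,t_*)=P_0+O(a^2|\ln a|)$.

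To prove that $\Sigma$ has one-sided limits, we note that $\cE$ is an infimum of functions affine in $t$. The pressure $P(R,t)$ is therefore convex in $t$, so that
\begin{equation}\label{quot}
\frac{P(R,t_*)-P(R,t)}{t-t_*}
\end{equation}
is a nonincreasing function of $t$.

Given a small $\epsilon>0$, we choose $R$ by $R^{1+\alpha}=\epsilon$. A value of $y$ with $\epsilon/2\le|y|\le\epsilon$ is attained at
\begin{equation}
t-t_*=\frac{y}{R^{2\alpha}\hat y'(t_*)}\left[1+O(R^{1-\alpha})\right].
\end{equation}
By (i), the numerator of (\ref{quot}) equals $y\,[\Sigma(y)+O(R^{1-\alpha}|\ln R|)]$ there. For any two such values $y_1<y_2$ it follows that
\begin{equation}\label{mono}
\Sigma(y_2)\le\Sigma(y_1)+C\epsilon^{(1-\alpha)/4}.
\end{equation}

The errors are summable over dyadic values of $\epsilon$. Thus $\Sigma(y')\ge\Sigma(y)-Cy^{(1-\alpha)/4}$ for all $0<y'<y$, and the bounded function $\Sigma$ has a limit $c_+$ as $y\to0^+$. The same argument gives a limit $c_-$ as $y\to0^-$. Taking $y_1<0<y_2$ in (\ref{mono}) shows that $c_+\le c_-$, and $P_{\rm hard}\le P_0$ shows that $c_+\ge0$. This proves (ii).

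\section{Positivity of the Contact}\label{sec:pos}

According to (\ref{n2}), a vanishing contact would make close pairs very rare. At small $\alpha$ the gas has too little kinetic energy for this. The argument below is in the spirit of Dyson's lower bound for bosons \cite{Dyson,LY}. In it, $C$ denotes absolute constants.

Consider the family (\ref{family}) with $t_*\le t\le t_*+1$. Since $\cE\le0$, the kinetic energy of the ground state is at most $N$. Moreover $N\ge-\cE$, and $\cE$ is at most its value for hard disks. For small $R$ and large $L$ we therefore have
\begin{equation}\label{dense}
\frac N{L^2}\ge\frac{P_0}2\ge\frac1{8C_2\alpha}.
\end{equation}
We tile the plane with squares of area $b^2=32C_2\alpha$, taking $\alpha$ so small that $b\le1$. At most $N/2$ of them meet $\Omega$. In every configuration, at least $N/2$ particles thus share their square with another particle.

For a point $\x'$ in such a square $Q$, and for $r_0\le b/2$, any real function satisfies
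\begin{equation}\label{dyson}
\int_Q\psi^2\le Cb^2\ln\frac b{r_0}\int_{3Q}|\nabla\psi|^2+C\frac{b^2}{r_0^2}\int_{|\x-\x'|<r_0}\psi^2 .
\end{equation}
Indeed, radial integration shows that the averages of $\psi$ over the disks of radii $r_0$ and $b$ about $\x'$ differ by at most $C[\ln(b/r_0)\int_{3Q}|\nabla\psi|^2]^{1/2}$. The Poincar\'e inequality on the tripled square $3Q$ then gives (\ref{dyson}).

We apply this to $|\Psi|$ as a function of $\x_j$, in each square containing another particle, and take the position of that particle for $\x'$. Summing over the squares and over $j$, we obtain
\begin{equation}\label{lower}
\frac N2\le C\alpha\,|\ln r_0|\,N+C\frac{\alpha}{r_0^2}\,L^2n_2(r_0).
\end{equation}

Let $k$ be an absolute constant so large that $q^k$ exceeds the constant in (\ref{n2}) and $q^{-k}\le b/2$. We choose $r_0=q^{-k}$. If $\alpha\ln q$ is small enough, the first term on the right-hand side of (\ref{lower}) is at most $N/4$. With (\ref{dense}), it follows that $n_2(r_0)\ge r_0^2$. Equation (\ref{n2}) now implies
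\begin{equation}
q^{-2k}\le q^k\left(\cC+q^{-4k}+L^{-1}\right),
\end{equation}
so that $\cC\ge\frac14q^{-3k}$ for small $R$ and large $L$.

We integrate (\ref{tan}) from $t_*$ to $t_*+1$, let $L\to\infty$, and divide by $y=R^{2\alpha}\hat y(t_*+1)$. In the limit $R\to0$ this gives
\begin{equation}
c_+\ge2\pi\alpha\,q^{-3k}>0,
\end{equation}
which is statement (iii).

\section{Quantum-Hall Values}\label{sec:hall}

The application in Ref.~\cite{Schakel} concerns odd integers, $\alpha=2l+1$. The leading term of (\ref{main2}) holds there too, and in fact for every rational $\alpha$ which is not an even integer.

Let $\bar\alpha$ be the distance from $\alpha$ to the even integers. Chapter~\ref{chap:frozen} and Eqs.~(\ref{H2}), (\ref{hardy}), (\ref{HF}), and (\ref{tail}) require only that $\alpha$ be rational and $\bar\alpha>0$. We repeat (\ref{agmon}) for all of $\phi$, with the weight $\max(r,2R)^{-\bar\alpha/2}$. The factor in square brackets becomes $\frac34$, and we find $\|\phi\|_R^2\le CR^{\bar\alpha}$.

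The deformation to hard disks then gives
\begin{equation}
|P-P_{\rm hard}(R)|\le CR^{\bar\alpha}|\ln R| .
\end{equation}
Hence $P(\mu)\sim P_0\mu^2$ for every model, and the transition is continuous. For odd $\alpha$, the ideal gas consists of free fermions and $P_0=1/(8\pi)$.

\section{Conclusions}

For rational $0<\alpha<1$, the one-loop flow of the CSGL theory has been shown to control the ground-state equation of state of the infinite system. Flux profile, shape of the potential, higher partial waves, and many-body encounters together change the pressure at fixed $y$ by a relative amount of at most order $\mu R^2|\ln\mu R^2|$. No assumption was made about the phase of the gas, which may be a superfluid or a crystal \cite{Kom}.

Several questions are left open. Our constants depend on the denominator of $\alpha$, so irrational statistics is not covered. The positivity of $c_\pm$ has been proved only when $\alpha\ln q$ is small; elsewhere $2\alpha$ is established only as a lower bound on the correction-to-scaling exponent. We have not shown that $c_+=c_-$, nor computed these numbers. Finite temperature, a background magnetic field, and impurities have not been included.

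\end{document}
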